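\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\sH}{{\sf H}}
\newcommand{\G}{\mathbb G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\hub}{{\rm hub}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\sfc}{{\sf c}}

\begin{document}

\title[Upper tails in the symmetry breaking regime]{Upper tail large deviations of subgraph counts at small constant density: the full symmetry breaking regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For constant $p$, the upper tail of the number of copies of a graph $\sH$ in $\G(n,p)$ is governed by the variational problem of Chatterjee and Varadhan. For regular $\sH$, Lubetzky and Zhao determined when its minimizer is constant. Describing the minimizer in the remaining, symmetry breaking, regime is a long-standing problem. We solve it for every connected regular $\sH$, every $p$ below a positive constant $p_0(\sH)$, and deviations of every size. All minimizers have at most two blocks. The minimizer is unique except at a single deviation, where a first order transition from a hub to a clique occurs. For connected irregular $\sH$ we prove uniqueness and the two-block structure for deviations up to any fixed multiple of the mean. The same results hold when the number of edges is fixed. In particular, at small edge density all entropy maximizers of the edge--triangle model above the Erd\H{o}s--R\'enyi curve have two blocks, and this region contains a discontinuous transition.
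\end{abstract}

\maketitle

\section{Introduction}

Fix a connected graph $\sH$ with $v$ vertices, $e$ edges and maximum degree $\Delta\ge2$. The upper tail problem asks how likely the Erd\H{o}s--R\'enyi graph $\G(n,p)$ is to contain $1+\delta$ times the expected number of copies of $\sH$, and what it looks like when it does. For regular $\sH$ and $p\to0$, the logarithmic asymptotics are known in both the Poisson and the localized regimes, by the work of Harel, Mousset and Samotij \cite{HMS} and of Basak and Basu \cite{BB}.

Much less is understood when $p$ is constant. Chatterjee and Varadhan \cite{CV} reduced this case to a variational problem, and Lubetzky and Zhao \cite{LZ1} determined, for regular $\sH$, when its solution is a constant function. For small $p$ this happens only for the very smallest and the very largest deviations. Everything in between is the \emph{symmetry breaking regime}. The problem of finding the solution there goes back to \cite{CV,LZ1}; see also the survey \cite{Ch}. The expected answer is a stochastic block model with two blocks. We prove this for all $p$ below a positive constant, and we locate a further phase transition inside the symmetry breaking regime.

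We need some notation. A \emph{graphon} is a symmetric measurable function $W:[0,1]^2\to[0,1]$. We identify graphons that differ by a measure preserving relabelling. Put
\[
t(W):=\int\prod_{uu'\in E(\sH)}W(x_u,x_{u'})\,dx,\qquad I_p(W):=\iint h_p(W),
\]
where $h_p(w):=w\log\frac wp+(1-w)\log\frac{1-w}{1-p}$. For $p<r<1$ define $\delta$ by $1+\delta=(r/p)^e$, and let
\begin{equation}\label{eq:var}
\Phi(p,r):=\min\{I_p(W):t(W)\ge r^e\}.
\end{equation}
Let ${\sf UT}$ be the event that the homomorphism density of $\sH$ in $\G(n,p)$ is at least $r^e$. By \cite{CV} (see \cite[Section 2]{LZ1} for general $\sH$), for fixed $p$ and $r$ we have $-n^{-2}\log\mathbb P({\sf UT})\to\frac12\Phi(p,r)$. Moreover, conditionally on ${\sf UT}$, the cut distance from $\G(n,p)$ to the set of minimizers of \eqref{eq:var} tends to zero in probability.

\begin{dfn}
The \emph{two-block graphon} $W[c;w_0,w_1,w_2]$ takes the value $w_j$ at $(x,y)$ when exactly $j$ of the points $x,y$ lie in $[0,c]$. For $0<c<1$ we call it a \emph{hub} if $w_0<\frac12<\min\{w_1,w_2\}$, and a \emph{clique} if $\max\{w_0,w_1\}<\frac12<w_2$. A constant graphon counts as a hub (with $c=0$) if its value is below $\frac12$, and as a clique (with $c=1$) otherwise.
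\end{dfn}

Let $\cS$ be the family of independent sets of $\sH$ that consist of vertices of degree $\Delta$, and let $P(\theta):=\sum_{S\in\cS}\theta^{|S|}$. Define $\theta(\delta)\ge0$ by $P(\theta(\delta))=1+\delta$. If $\sH$ is regular, the equation $2\theta(\delta)=\delta^{2/v}$ has a unique positive solution $\delta_\star$ (Lemma \ref{lem:P}). For the triangle, $\delta_\star=27/8$. Our main result is as follows.

\begin{thm}\label{thm:main}
Let $\sH$ be connected with $\Delta\ge2$. Put $M=\infty$ if $\sH$ is regular, and otherwise fix any $M<\infty$. There is $p_0=p_0(\sH,M)>0$ such that the following hold for $0<p\le p_0$ and $p<r<\min\{1,Mp\}$.
\begin{enumerate}
\item[(a)] Every minimizer of \eqref{eq:var} is a hub or a clique. In particular, it has at most two blocks.
\item[(b)] If $\sH$ is irregular, the minimizer is unique and is a hub.
\item[(c)] If $\sH$ is regular, there is $r_\star=r_\star(p)$, with $(r_\star/p)^e\to1+\delta_\star$ as $p\to0$, such that the minimizer is unique for $r\ne r_\star$. It is a hub for $r<r_\star$ and a clique for $r>r_\star$. At $r_\star$ there are exactly two minimizers, one of each kind, and the minimal value is not differentiable in $r$.
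\end{enumerate}
\end{thm}

Thus the rate is given by an explicit problem in four real variables, and for $r\neq r_\star$ the conditioned graph converges to a single block model.

If the number of edges is fixed, with edge density $\varrho$, then \eqref{eq:var} is replaced by
\begin{equation}\label{eq:micro}
\min\Big\{I_\varrho(W):\iint W=\varrho,\ t(W)\ge r^e\Big\},
\end{equation}
see \cite{RS1,DL}. This is the same as maximizing the entropy under the two constraints. For regular $\sH$ the largest feasible value of $r$ is $\varrho^{1/\Delta}$.

\begin{thm}\label{thm:micro}
Let $\sH$ and $M$ be as in Theorem \ref{thm:main}. There is $\varrho_0>0$ such that, for $0<\varrho\le\varrho_0$ and $\varrho<r<\min\{\varrho^{1/\Delta},M\varrho\}$, conclusions {\rm(a)--(c)} hold for the minimizers of \eqref{eq:micro}, with $\varrho$ in place of $p$ and with a possibly different $r_\star$.
\end{thm}

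\begin{rmk}
As $p\to0$, the optimal hub in \eqref{eq:var} has $c=(\theta(\delta)+o(1))p^\Delta$, $w_0\sim p$ and $w_1,w_2\to1$. The optimal clique has $c^v\sim\delta p^e$, $w_0\sim w_1\sim p$ and $w_2\to1$. See Proposition \ref{prop:two}. So at $r_\star$ the size of the small block jumps from order $p^\Delta$ to order $p^{\Delta/2}$.
\end{rmk}

\begin{rmk}
For the triangle, \eqref{eq:micro} is the edge--triangle model above the Erd\H{o}s--R\'enyi curve. In the phase portrait conjectured in \cite{KRRS2}, this region is a single phase with two-block optimizers. Theorem \ref{thm:micro} confirms the two-block structure at small edge density. It also shows that the optimizer does not vary continuously over the region.
\end{rmk}

\begin{rmk}
Our proof gives no explicit value of $p_0$. It does not reach the critical density at which symmetry breaking disappears, which is about $0.119$ for the triangle, so the problem for larger $p$ remains open. For irregular graphs some bound on $r/p$ is to be expected. Indeed, when $p\to0$ with $r$ fixed, \eqref{eq:var} turns into an extremal problem in which three blocks can beat both a hub and a clique \cite{DS}.
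\end{rmk}

\subsection{Background and related results}

The nonlinear large deviation theory of Chatterjee and Dembo \cite{CD} connected the variational problem with sparse random graphs. Its leading order as $p\to0$ was found by Lubetzky and Zhao \cite{LZ2} for cliques, and by Bhattacharya, Ganguly, Lubetzky and Zhao \cite{BGLZ} in general. The polynomial $P$ and the competition between a hub and a clique come from these papers. The corresponding tail asymptotics were carried to much smaller $p$ in \cite{HMS,BB} and, for irregular graphs, in \cite{CHMS}. Approximate descriptions of the conditioned graph for $p\to0$ were obtained in \cite{HMS} and by Cook and Dembo \cite{CoD}. None of these results identifies a minimizer at any fixed $p$.

To our knowledge, non-constant minimizers of \eqref{eq:var} and \eqref{eq:micro} for regular $\sH$ have been identified before only near boundary curves. Kenyon, Radin, Ren and Sadun \cite{KRRS1} proved the two-block structure for \eqref{eq:micro} just above the Erd\H{o}s--R\'enyi curve. Radin and Sadun \cite{RS2} treated the edge--triangle model near the boundary of the feasible region. The closest work is that of Lim, Im, Kim, Nam and Yang \cite{LIKNY} on two-block minimizers of \eqref{eq:var} for regular $\sH$, which, as we understand it, concerns the vicinity of the Lubetzky--Zhao phase boundary. Theorems \ref{thm:main} and \ref{thm:micro} cover the whole range of $r$ for regular $\sH$. In this range the size of the small block takes many different orders of magnitude.

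We use three earlier ideas. Proposition \ref{prop:stable} is a stability version of the theorem of \cite{BGLZ}. For fixed $\delta$, statements of this kind appear in \cite{HMS,CoD}, and our proof uses the degree product bounds and the pigeonholing over degree scales of \cite{BGLZ,HMS,BB}. The principle that each row of an optimal graphon maximizes a \emph{worth} functional is taken from \cite{RS2}. The function $x\mapsto h_p(x^{1/\Delta})$ was brought into the subject in \cite{LZ1}.

The new step is the passage from approximate to exact structure. We classify all maximizers of the worth, uniformly in $r$. This confines the values of a minimizer to two intervals on which $h_p(x^{1/\Delta})$ is convex, and then averaging two rows of the same class shows that they are equal.

\section{Preliminaries and proof outline}\label{sec:prelim}

The number of vertices $n$ plays no further role. All asymptotic notation refers to a sequence of pairs $(p,r)$ with $p\to0$ and $p<r<1$, where $r=O(p)$ if $\sH$ is irregular. To prove a statement for all small $p$, it suffices to find in every such sequence a subsequence along which it holds. We therefore pass to subsequences freely. In particular we assume that $\delta\to\bar\delta\in[0,\infty]$, and we write $\theta=\theta(\bar\delta)$ when $\bar\delta<\infty$. The notation $a\sim b$ means $a/b\to1$, and $a\asymp b$ means $a=O(b)$ and $b=O(a)$.

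We abbreviate $h=h_p$, $I=I_p$, $L=\log(1/p)$ and $W_x=W(x,\cdot)$. The norm $\|\cdot\|$ is always that of $L^\Delta$. For $S\subset V(\sH)$, let $\deg S$ be the sum of the degrees in $S$, and let $N(S)$ be the set of neighbours of $S$.

Finner's inequality \cite{F} states that if $g_1,\dots,g_k$ are functions on a cube $[0,1]^m$, and each coordinate enters at most $\Delta$ of them, then
\begin{equation}\label{eq:finner}
\int\prod_i|g_i|\le\prod_i\|g_i\|.
\end{equation}
Telescoping gives the following \emph{replacement rule}. If $\|g_i\|=O(\rho_i)$, then changing each $g_i$ by $o(\rho_i)$ in norm changes $\int\prod_ig_i$ by $o(\prod_i\rho_i)$.

Given $W$ and $f,g:[0,1]\to[0,1]$, we define rooted densities for a vertex $u$ and an edge $uu'$ of $\sH$:
\begin{align*}
t_u(f)&:=\int\prod_{i\sim u}f(x_i)\prod_{ij\in E(\sH-u)}W(x_i,x_j)\,dx,\\
t_{uu'}(f,g)&:=\int\prod_{i\sim u,\,i\ne u'}f(x_i)\prod_{i\sim u',\,i\ne u}g(x_i)\prod_{ij\in E(\sH-u-u')}W(x_i,x_j)\,dx.
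\end{align*}
Let $T(f):=\sum_ut_u(f)$ and $T(f,g):=\sum t_{uu'}(f,g)$, where the second sum is over ordered pairs of adjacent vertices. If $\|W\|=O(r)$ and $f,g\ge p$, then \eqref{eq:finner} gives
\begin{equation}\label{eq:pair}
T(f,g)=O\Big(r^{e-\Delta}\big(\|f\|\,\|g\|/r\big)^{\Delta-1}\Big).
\end{equation}
For irregular $\sH$ this uses $r=O(p)$.

Call $w\in[p,1)$ \emph{small} if $h'(w)\le p^{1/3}$, and \emph{large} if $h'(w)\ge\frac32L$.

\begin{lem}\label{lem:h}
\begin{enumerate}
\item[(a)] Uniformly in $w\in[0,1]$, we have $h(w)=Lw+O(1)$ and
\[
L(w-p)^2\le(1+o(1))\max\{w,L^{-1/2}\}\,h(w).
\]
\item[(b)] If $\|f\|/p\to\infty$, then $\int h(f)\ge(1-o(1))L\|f\|^\Delta$.
\item[(c)] If $w/p\to\infty$ and $h(w)\le(\gamma+o(1))Lw^\Delta$ for a constant $\gamma$, then $\gamma w\ge1-o(1)$.
\item[(d)] Small values equal $p(1+O(p^{1/3}))$, and large values equal $1-o(1)$. Uniformly over both intervals, $(1-w)h'(w)=o(1)$. On each of them $h(w)$ is a strictly convex function of $w^\Delta$.
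\end{enumerate}
\end{lem}

\begin{proof}
The first estimate in (a) is immediate, and it implies the second for $w\ge L^{-1/2}$. For smaller $w$, note that $h(w)/(w-p)^2=\int_0^1(1-s)h''(p+s(w-p))\,ds$ decreases on $[0,\frac12]$. Parts (b) and (c) follow from (a), as $\Delta\ge2$. For (d), we have $h'(w)=\log\frac{w(1-p)}{p(1-w)}$, so $1-w\le\exp(L-h'(w))$. This gives all claims but the last. Finally, the second derivative of $h$ with respect to $w^\Delta$ has the sign of $1-(\Delta-1)(1-w)h'(w)$.
\end{proof}

\begin{lem}\label{lem:P}
If $\sH$ is regular, then $xP'(x)<\frac v2(P(x)-1)$ for $x>0$. There is $\delta_\star>1$ such that $2\theta(\delta)-\delta^{2/v}$ has the sign of $\delta-\delta_\star$ for all $\delta>0$.
\end{lem}

\begin{proof}
Independent sets have size at most $v/2$, with equality only for the two sides of a bipartition. Since $v\ge3$ and $P$ has a linear term, the inequality follows. So $(P(x)-1)/(2x)^{v/2}$ is strictly decreasing. It exceeds $1$ at $x=\frac12$, and its limit at infinity is at most $\frac12$.
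\end{proof}

Put $\sfc(\delta):=\min\{2\theta(\delta),\delta^{2/v}\}$ if $\sH$ is regular. Otherwise put $\sfc(\delta):=2\theta(\delta)$ and $\delta_\star:=\infty$.

\begin{dfn}[Near-optimal graphon]
A sequence of graphons $W$ is \emph{near-optimal} if $t(W)\ge r^e$ and $I(W)\le\sfc(\delta)Lp^\Delta+o(Lr^\Delta)$.
\end{dfn}

Minimizers are near-optimal, by two standard constructions. The graphon $W[c;p,1,1]$ has $I\le2Lc$, and $t\sim P(c/p^\Delta)p^e$ when $c=O(p^\Delta)$. The graphon $W[c;p,p,1]$ has $I=Lc^2$ and $t\ge c^v+(1-c)^vp^e$.

\begin{dfn}[Equilibrium]
A graphon $W$ with $t(W)=r^e$ is an \emph{equilibrium} with multiplier $\lambda\ge0$ if almost every row $W_x$ maximizes the \emph{worth}
\[
\Psi(f):=\lambda T(f)-\int h(f)
\]
over all measurable $f:[0,1]\to[0,1]$.
\end{dfn}

\begin{lem}\label{lem:eq}
Suppose that $W$ minimizes $I$ among the graphons with $t\ge r^e$ in some $L^1$ neighbourhood of $W$. Then $W$ is an equilibrium. In any equilibrium, every maximizer $f$ of $\Psi$ satisfies $f\ge p$, and
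\begin{gather}
h'(W(x,y))=\lambda T(W_x,W_y)\quad\text{for almost all }x,y,\label{eq:EL}\\
0\le\max\Psi=\lambda vr^e-I(W).\label{eq:max}
\end{gather}
\end{lem}

\begin{proof}
We have $t(W)=r^e$, since otherwise $(1-s)W+sp$ would be better for small $s>0$. Let $\mathcal K\subset\mathbb R^2$ be the set of all pairs $k(f)=(T(f),\int h(f))$, and let $\mathcal K_0$ be the essential range of $x\mapsto k(W_x)$. Replace the rows and columns in finitely many disjoint sets $E_i$, of total measure $s$, by functions $f_i$, leaving $W$ unchanged on $(\bigcup_iE_i)^2$. This changes $(t,I/2)$ by
\[
\sum_i\int_{E_i}\big(k(f_i)-k(W_x)\big)\,dx+O(s^2),
\]
where $p$ is fixed and $s\to0$. Hence the convex cone generated by $\mathcal K-\mathcal K_0$ misses the open quadrant $(0,\infty)\times(-\infty,0)$. By separation there are $\lambda,\mu\ge0$, not both zero, such that almost every row maximizes $\lambda T(f)-\mu\int h(f)$.

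Suppose $\mu=0$. Then $t_u(W_x)=t_u(1)$ for every $u$. So the integrand of $t(W)$ is almost everywhere unchanged when the factors at any one vertex $u$ are deleted. It therefore depends on no variable, it is a positive constant, and $W\equiv1$. This contradicts $r<1$. So we may take $\mu=1$.

Now let $f$ maximize $\Psi$. The functional $T$ is Lipschitz in $L^1$, while $h'$ is infinite at $0$ and $1$. So $f$ is essentially bounded away from $0$ and $1$. Differentiating gives $h'(f(y))=\lambda T(f,W_y)\ge0$, which proves $f\ge p$ and \eqref{eq:EL}. Finally, $\Psi(p)\ge0$, and integrating $\Psi(W_x)$ over $x$ gives \eqref{eq:max}.
\end{proof}

The proof has three steps. First, a near-optimal graphon is close in $L^\Delta$ to one of the two models
\[
W^\hub_A:=p\one_{A^c\times A^c}+\one_{A\times A^c}+\one_{A^c\times A},\qquad W^\cl_A:=p\one_{A^c\times A^c}+\one_{A\times A}.
\]
This alone leaves room for many further blocks of small measure. Second, the replacement rule lets us evaluate $T(f)$ with an error that is small compared with $r^{e-\Delta}\|f\|^\Delta$, whatever the size of $\|f\|$. This is accurate enough to classify every row of an equilibrium, and it leads to exactly two blocks. Third, the equations for the block parameters form a contraction in logarithmic coordinates, which gives uniqueness.

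\subsection*{Outline of the rest of the paper}
Section \ref{sec:main} states the three steps and deduces both theorems from them. Sections \ref{sec:stable}, \ref{sec:two} and \ref{sec:unique} prove the steps in turn.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:micro}}\label{sec:main}

\begin{prop}\label{prop:stable}
Let $W$ be near-optimal. Along a subsequence, there are sets $A\subset[0,1]$ for which one of the following holds.
\begin{enumerate}
\item[(H)] $\bar\delta<\infty$, $\bar\delta\le\delta_\star$, $|A|/p^\Delta\to\theta$, and $\|W-W_A^\hub\|=o(p)$.
\item[(K)] $\sH$ is regular, $\bar\delta\ge\delta_\star$, $|A|^v\sim\delta p^e$, and $\|W-W_A^\cl\|=o(r)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:two}
Let $W$ be a near-optimal equilibrium with multiplier $\lambda$. Along a further subsequence $W=W[c;w_0,w_1,w_2]$, where the parameters that occur satisfy the following.
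\begin{enumerate}
\item[(H)] $c/p^\Delta\to\theta$, the value $w_0$ is small, and $w_1,w_2$ are large. With $\lambda_\hub:=Lp^{\Delta-e}/P'(\theta)$ we have $\lambda\le(1+o(1))\lambda_\hub$, and $\lambda\sim\lambda_\hub$ if $c>0$.
\item[(K)] $c^v\sim\delta p^e$, the values $w_0,w_1$ are small, and $w_2$ is large. If $c<1$, then $\lambda\sim\lambda_\cl:=L/(vc^{v-2})$.
\end{enumerate}
In both cases $h'(w_0)=O(Lp^{\Delta-1})$.
\end{prop}

\begin{prop}\label{prop:unique}
Two near-optimal equilibria with the same $(p,r)$, both in case {\rm(H)} or both in case {\rm(K)}, coincide along a subsequence.
\end{prop}

\begin{lem}\label{lem:slope}
Let $\sH$ be regular, let $\bar\delta=\delta_\star$, and let $W$ be a near-optimal equilibrium with multiplier $\lambda$. If $r'\sim r$, then there is a graphon $W'$ with $\iint W'=\iint W$, $t(W')=(r')^e$ and
\[
I(W')-I(W)=(2+o(1))\lambda\big((r')^e-r^e\big).
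\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:eq}, minimizers are near-optimal equilibria. So Proposition \ref{prop:two} gives (a). By Proposition \ref{prop:unique}, for small $p$ there is at most one minimizer of each kind. This gives (b), since (K) requires regularity.

Let $\sH$ be regular. When $\bar\delta=\delta_\star$, the block size in case (K) satisfies $c^2\sim2\theta p^\Delta$ and $c^v\sim(P(\theta)-1)p^e$. By Lemma \ref{lem:P},
\begin{equation}\label{eq:gap}
\frac{\lambda_\cl}{\lambda_\hub}\to\frac{2\theta P'(\theta)}{v(P(\theta)-1)}<1.
\end{equation}
Suppose that, along a sequence $p\to0$, a clique is optimal at $r$ and a hub is optimal at some $r'>r$. By Proposition \ref{prop:stable}, the corresponding values of $\delta$ both tend to $\delta_\star$. Applying Lemma \ref{lem:slope} to each of the two minimizers gives
\[
(2+o(1))\lambda_\hub\le\frac{\Phi(p,r')-\Phi(p,r)}{(r')^e-r^e}\le(2+o(1))\lambda_\cl,
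\]
which contradicts \eqref{eq:gap}. Now let $r_\star$ be the supremum of those $r$ at which a hub is optimal. For small $p$, only a hub is optimal below $r_\star$ and only a clique above it. Proposition \ref{prop:stable} gives $(r_\star/p)^e\to1+\delta_\star$.

Fix a small $p$. A limit point of the optimal hubs as $r\uparrow r_\star$ is feasible at $r_\star$ and costs at most $\Phi(p,r_\star)$, so it is a minimizer. Lemma \ref{lem:slope} holds for every sequence $r'$, hence uniformly for $|r'/r_\star-1|\le p$. It shows that $\Phi(p,\cdot)$ is right continuous at $r_\star$. So a limit point of the optimal cliques as $r\downarrow r_\star$ is also a minimizer. By Proposition \ref{prop:two}, these limits are a hub and a clique. Applying Lemma \ref{lem:slope} to them, the difference quotients of $\Phi$ at $r_\star$ with respect to $r^e$ are at least $(2+o(1))\lambda_\hub$ on the left and at most $(2+o(1))\lambda_\cl$ on the right. Together with \eqref{eq:gap}, this proves (c).
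\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:micro}]
The difference $I_p(W)-I_\varrho(W)$ is a continuous function of $p$ and the edge density $\iint W$. Let $\cW$ be a closed subset of the compact space of graphons with the cut metric. Then the pairs $(p,W)$ such that $W$ minimizes $I_p$ on $\cW\cap\{t\ge r^e\}$ form a closed set. We also have the following.
\begin{itemize}
\item[$(*)$] Suppose that, for some $p$, the minimizer of $I_p$ on $\cW\cap\{t\ge r^e\}$ is unique and has edge density $\varrho$. Then every minimizer of \eqref{eq:micro} that lies in $\cW$ equals it.
\end{itemize}
By Proposition \ref{prop:two}, a near-optimal equilibrium satisfies
\begin{equation}\label{eq:density}
p\le\iint W\le p+O(p^{4/3})+O(r^\Delta).
\end{equation}
Consider a sequence $(\varrho,r)$ with $\varrho\to0$. We show that each minimizer of \eqref{eq:micro} is a near-optimal equilibrium for some $p\le\varrho$, and that there is at most one of each kind.

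\emph{Case 1: $(r/\varrho)^e$ stays away from $1+\delta_\star$.} At $p=\varrho$ the minimizers of \eqref{eq:var} have edge density at least $\varrho$. At some smaller $p$ they have edge density less than $\varrho$. For irregular $\sH$, take $p=\varrho/2$ and use \eqref{eq:density}. For regular $\sH$, take $p$ small and use $L\iint W-O(1)\le I(W)\le Lr^\Delta$. By closedness, at some intermediate $p$ there are minimizers with edge density at least $\varrho$ and at most $\varrho$. If they differ, then $r=r_\star(p)$ by Theorem \ref{thm:main}, and $p\sim\varrho$ by \eqref{eq:density}. This is excluded in the present case. So the minimizer is unique, and $(*)$ applies with $\cW$ the set of all graphons.

\emph{Case 2: $\sH$ is regular and $(r/\varrho)^e\to1+\delta_\star$.} The star density $\sigma(W):=\int(\int W_x)^\Delta dx$ is continuous in the cut metric. Let
\[
\cW^+:=\{\sigma\ge(1+\theta/2)\varrho^\Delta\},\qquad\cW^-:=\{\sigma\le(1+\theta/2)\varrho^\Delta\},\qquad\theta=\theta(\delta_\star).
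\]
Let $p$ range over $J:=[(1-\varrho^{1/4})\varrho,\varrho]$. Alternative (H) of Proposition \ref{prop:stable} gives $\sigma\sim(1+\theta)p^\Delta$, and (K) gives $\sigma\sim p^\Delta$. Both constructions of Section \ref{sec:prelim} are near-optimal here, so both $\cW^+$ and $\cW^-$ contain near-optimal graphons. Hence the minimizers of $I_p$ on $\cW^\pm\cap\{t\ge r^e\}$ are near-optimal. They satisfy (H) and (K) respectively, so the constraint on $\sigma$ is slack. By Lemma \ref{lem:eq} they are equilibria.

By Proposition \ref{prop:unique}, once $\varrho$ is small these restricted minimizers are unique for all $p\in J$. So their edge densities are continuous in $p$. By \eqref{eq:density}, each of the two edge densities equals $\varrho$ somewhere in $J$. Now apply $(*)$ to $\cW^+$ and to $\cW^-$, which together cover all graphons.

This proves (a) and (b). By \eqref{eq:density} we have $p\sim\varrho$ whenever $r=O(\varrho)$, and in particular whenever the minimizer is a hub. The competitors of Lemma \ref{lem:slope} preserve the edge density, so they change $I_\varrho$ and $I_p$ by the same amount. The proof of Theorem \ref{thm:main}(c) therefore applies unchanged.
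\end{proof}

\section{Near-optimal graphons are close to a hub or a clique}\label{sec:stable}

We begin with the case of near equality in Finner's inequality.

\begin{lem}\label{lem:clique}
Let $\sH$ be regular. Let $Y$ be a sequence of graphons with $\iint Y\le(1+o(1))a^2$ and $t(Y)\ge(1-o(1))a^v$, where $a>0$. Then $\|Y-\one_{A\times A}\|^\Delta=o(a^2)$ for some sets $A$ with $|A|\sim a$.
\end{lem}

\begin{proof}
Put $\mu=\iint Y^\Delta$. Let $Q=Y^\Delta/\mu$, a probability density, and let $q$ be its marginal. Fixing the images of the ends of one edge and applying \eqref{eq:finner} to the other variables, and then using H\"older's inequality, we get
\[
t(Y)\le\mu^{v/2}\iint Q^{1/\Delta}(q\otimes q)^{1-1/\Delta}\le\mu^{v/2}\Big(\iint\sqrt{Q\,(q\otimes q)}\Big)^{2/\Delta}\le\mu^{v/2}.
\]
Since $\mu\le\iint Y$, it follows that $\mu\sim\iint Y\sim a^2$ and $\iint|Q-q\otimes q|\to0$. Also $\iint(1-Y)Q\le\mu^{-1}\iint(Y-Y^\Delta)\to0$.

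Put $\phi=\sqrt\mu\,q$. These estimates show that $\phi(x)\phi(y)\to1$ in probability under $Q$, hence also under $q\otimes q$. Under the latter law the two factors are independent and identically distributed, so $\phi\to1$ in probability under $q$. Let $A=\{|\phi-1|\le\varepsilon\}$, where $\varepsilon\to0$ so slowly that $\int_Aq\to1$. Then $\int|\phi-\one_A|=o(a)$. Therefore
\[
\|Y-\one_{A\times A}\|^\Delta\le\iint|Y^\Delta-\one_{A\times A}|=o(a^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stable}]
Let $Y:=W\one_{\{W>L^{-1/2}\}}$. Since $I(W)=O(Lr^\Delta)$, Lemma \ref{lem:h}(a) gives
\begin{equation}\label{eq:Y}
\iint Y\le\sfc(\delta)p^\Delta+o(r^\Delta),\qquad\|W-p-Y\|=o(r),\qquad\|W\|=O(r).
\end{equation}
If $\bar\delta=0$, then (H) holds with $A=\emptyset$. If $\bar\delta=\infty$, then $\sH$ is regular and $p=o(r)$. So $t(Y)\ge(1-o(1))r^e$ by replacement, and Lemma \ref{lem:clique} with $a=r^{\Delta/2}$ gives (K). Assume from now on that $0<\bar\delta<\infty$.

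Put $D(x):=\|\max\{W_x,p\}\|^\Delta$, so that $\int D=O(p^\Delta)$. Let $K=\lfloor\log L\rfloor$, and note that $K^K=p^{-o(1)}$. For $1\le k\le K$, let $Z_k$ be the set where $D/p^\Delta$ or $1/D$ lies in $(K^k,K^{k+1}]$. These sets are disjoint, so we can fix $k$ with $\int_{Z_k}\int Y=o(p^\Delta)$. The complement of $Z_k$ splits into
\[
V_0:=\{D\le K^kp^\Delta\},\quad V_1:=\{K^{k+1}p^\Delta<D<K^{-k-1}\},\quad V_2:=\{D\ge K^{-k}\}.
\]
By Markov's inequality, $|V_0|\to1$, $|V_2|=O(K^kp^\Delta)$ and $|V_1\cup V_2|=O(K^{-k-1})$. In particular $V_2\times(V_1\cup V_2)$ has area $o(p^\Delta)$.

Let $Y_0$, $Y_1$ and $Y_2$ be the restrictions of $Y$ to the sets $V_0\times(V_0\cup V_1)$, $V_1\times V_1$ and $V_2\times V_0$, each taken together with its transpose. We have shown that $\iint(Y-Y_0-Y_1-Y_2)=o(p^\Delta)$. On the support of $Y_0$ we have $D(x)D(y)\le p^\Delta/K$. So \eqref{eq:pair} gives
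\[
t(W)-t(W-Y_0)\le\iint Y_0(x,y)\,T(W_x,W_y)=o(p^e).
\]
By replacement and the connectedness of $\sH$,
\begin{equation}\label{eq:split}
t(W)=t(p\one_{V_0\times V_0}+Y_2)+t(Y_1)+o(p^e).
\end{equation}

For $x\in V_2$ let $d(x):=\int_{V_0}Y_x$. We may assume that $p^{-\Delta}\int_{V_2}d\to\alpha$ and $p^{-\Delta}\iint Y_1\to\beta$. By \eqref{eq:Y}, $2\alpha+\beta\le\sfc:=\sfc(\bar\delta)$.

Split the first term of \eqref{eq:split} according to the set $S$ of vertices mapped to $V_2$, which must be independent. By \eqref{eq:finner}, a set $S\in\cS$ contributes at most $(\alpha^{|S|}+o(1))p^e$. If $S$ contains a vertex of degree less than $\Delta$, we can insert an extra factor $\one_{V_2}$ at that vertex, so the contribution is $o(p^e)$. A singleton in $\cS$ contributes at most $p^{e-\Delta}\int_{V_2}d^\Delta$. Hence
\begin{equation}\label{eq:budget}
1+\bar\delta\le P(\alpha)-p^{-\Delta}\int_{V_2}(d-d^\Delta)+p^{-e}t(Y_1)+o(1).
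\end{equation}

If $\sH$ is irregular, inserting a factor $\one_{V_1}$ shows that $t(Y_1)=o(p^e)$. Then $\alpha=\theta$ and $\beta=0$. If $\sH$ is regular, then $t(Y_1)\le(\beta^{v/2}+o(1))p^e$. The function $x\mapsto P((\sfc-x)/2)+x^{v/2}$ is strictly convex on $[0,\sfc]$ and is at most $1+\bar\delta$ at both endpoints. So in all cases \eqref{eq:budget} forces
\[
\beta=0,\ \ 2\alpha=\sfc=2\theta\qquad\text{or}\qquad\alpha=0,\ \ \beta=\sfc=\bar\delta^{2/v}.
\]
Either way $2\alpha+\beta=\sfc$, so $\iint Y_0=o(p^\Delta)$.

In the first case $\bar\delta\le\delta_\star$, and \eqref{eq:budget} gives $\int_{V_2}\min\{d,1-d\}=o(p^\Delta)$. For $A=\{x\in V_2:d(x)>\frac12\}$, this integral is the $L^1$ distance between $Y\one_{V_2\times V_0}$ and $\one_{A\times[0,1]}$. So (H) holds. In the second case $\bar\delta\ge\delta_\star$ and $t(Y_1)\sim\bar\delta p^e$. So Lemma \ref{lem:clique}, applied to $Y_1$, gives (K).
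\end{proof}

\section{Near-optimal equilibria have two blocks}\label{sec:two}

In this section we prove Proposition \ref{prop:two}. Let $W$ be a near-optimal equilibrium, and let $A$ be given by Proposition \ref{prop:stable}. We discard the null set of rows that do not maximize $\Psi$. An estimate proved for every sequence of maximizers, along every subsequence, holds uniformly over all maximizers. We use this without further comment.

\subsection{The hub case}

Assume (H). We claim that, uniformly in $f\ge p$,
\begin{equation}\label{eq:Thub}
p^{\Delta-e}T(f)=P'(\theta)\Big(\int f\Big)^\Delta+o(\|f\|^\Delta)+O(p\|f\|^{\Delta-1}).
\end{equation}
By \eqref{eq:finner}, a root $u$ of degree less than $\Delta$ contributes to the last term. If $u$ has degree $\Delta$, replace $W$ by $W_A^\hub$ and split according to the independent set $S$ mapped to $A$. If $S$ contains a neighbour of $u$, one factor has norm $\|f\one_A\|=O(p)$, so we again get the last term. Otherwise the contribution is $(1+o(1))|A|^{|S|}p^{-\deg S}(\int_{A^c}f)^\Delta$. The coefficient tends to $\theta^{|S|}$ if $S\cup\{u\}\in\cS$, and to zero if not. Summing over $u$ and $S$ proves \eqref{eq:Thub}.

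By \eqref{eq:max}, $\lambda T(1)-L\le\lambda vr^e$. Together with \eqref{eq:Thub}, this shows that $\lambda/\lambda_\hub\to\gamma\le1$ along a subsequence.

\emph{Step 1: two classes of rows.} Let $f$ be a sequence of maximizers with $\|f\|/p\to\infty$, and put $b=\int f$. From $\Psi(f)\ge0$, \eqref{eq:Thub} and Lemma \ref{lem:h}(b) we get
\[
(1-o(1))L\|f\|^\Delta\le\int h(f)\le(\gamma+o(1))Lb^\Delta.
\]
Thus $b/p\to\infty$, and $h(b)\le(\gamma+o(1))Lb^\Delta$ by Jensen's inequality. Lemma \ref{lem:h}(c) now gives $\gamma=1$ and $b\to1$.

Call $x$ \emph{high} if $\int W_x>\frac12$, and \emph{low} otherwise. We have shown that, uniformly, high rows have $\int W_x\to1$ and low rows have $\|W_x\|=O(p)$. Also $\gamma=1$ if there are high rows. If $x$ lies in the symmetric difference of $A$ and the high set, then the rows of $W$ and $W_A^\hub$ at $x$ are at distance at least $\frac12$. So this symmetric difference has measure $o(p^\Delta)$, and we may take $A$ to be the high set. By \eqref{eq:EL} and \eqref{eq:pair},
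\begin{equation}\label{eq:lowlow}
h'(W(x,y))=O(Lp^{\Delta-1})\quad\text{for low }x,y.
\end{equation}
So $W$ is small on $A^c\times A^c$. For the next two steps we assume that $|A|>0$, so that $\gamma=1$.

\emph{Step 2: low rows are joined to the hub.} We claim that every low row $f$ satisfies
\begin{equation}\label{eq:lowrow}
\|f-p\one_{A^c}-\one_A\|=o(p).
\end{equation}
By \eqref{eq:lowlow}, $f\sim p$ uniformly on $A^c$. This suffices if $\theta=0$. Let $\theta>0$, and let $s$ be the average of $f$ over $A$. Replacing $W$ by $W_A^\hub$ gives
\[
p^{-e}T(f)=\sum_{S\in\cS}\theta^{|S|}\sum_{u\notin S}s^{|N(u)\cap S|}+o(1).
\]
The same formula with $s=1$ holds for $f':=\max\{f,\one_A\}$. By Lemma \ref{lem:h}(a),
\[
\int h(f')-\int h(f)=(\theta(1-s)+o(1))Lp^\Delta.
\]
Since $\lambda p^e\sim Lp^\Delta/P'(\theta)$ and $\theta P'(\theta)=\sum_S|S|\theta^{|S|}$, we obtain
\[
0\ge\frac{P'(\theta)}{Lp^\Delta}\big(\Psi(f')-\Psi(f)\big)\ge(1-s)\sum_{S\in\cS}\theta^{|S|}\big(|N(S)|-|S|\big)-o(1).
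\]
Counting edges shows that $|N(S)|\ge|S|$ for $S\in\cS$, and the inequality is strict for singletons. Hence $s\to1$, which proves \eqref{eq:lowrow}.

\emph{Step 3: the remaining values are large.} Let $x$ be high and $y$ low. In the terms $t_{uu'}(W_x,W_y)$ with $\deg u=\Delta$, replace $W$ by $W_A^\hub$, $W_x$ by $\one_{A^c}$, and $W_y$ by $p\one_{A^c}+\one_A$. The error is $o(p^{e-\Delta})$. Counting as in the proof of \eqref{eq:Thub}, we find that $T(W_x,W_y)\ge(\Delta P'(\theta)-o(1))p^{e-\Delta}$. So $h'(W(x,y))\ge(\Delta-o(1))L$ by \eqref{eq:EL}.

Now let both $x$ and $y$ be high. If $\sH$ is a star, then $T(W_x,W_y)\to2\Delta$ and $\lambda\sim L$. Otherwise $\sH$ has an edge $uu'$ with $\deg u=\Delta$ and $\deg u'\ge2$. As $W\ge p$, this edge gives $T(W_x,W_y)\ge(1-o(1))p^{e-\Delta-1}$. In every case $W(x,y)$ is large.

\subsection{The clique case}

Assume (K). Put $a=|A|$ and $\omega=p/a^{2/\Delta}$. Then $a^2\asymp r^\Delta$ and $p^\Delta=o(a)$. Also $\omega^e\to1/\bar\delta<1$, by Lemma \ref{lem:P}. By replacement and connectedness, if $\|f-\one_A\|^\Delta$ and $\|g-\one_A\|^\Delta$ are $o(a)$, then
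\begin{equation}\label{eq:Thigh}
T(f)\sim va^{v-1},\qquad T(f,g)\sim\Delta va^{v-2}.
\end{equation}

\emph{Step 1: the multiplier.} Put $\gamma_p:=\lambda va^{v-2}/L$, and assume that $\gamma_p\to\gamma\in[0,\infty]$ and that $a$ converges. By (K), some row $f$ has $\|f-\one_A\|^\Delta=o(a)$. It satisfies $\int h(f)\ge(1-o(1))La$ and $\Psi(f)\ge0$, so $\gamma\ge1$. Next test \eqref{eq:max} with the function $\max\{p,\one_A\}$. Since $I(W)\ge(1-o(1))La^2$, this gives
\[
(1-o(1))\gamma_p-1\le a\big((1+1/\bar\delta+o(1))\gamma_p-1+o(1)\big).
\]
If $a\not\to0$, then $\bar\delta=\infty$. Hence $\gamma=1$ unless $a\to1$.

If $a\to1$ and $\gamma>1$, then $\Psi(f)/(\lambda v)=(\int f)^\Delta-\gamma^{-1}\int f+o(1)$ uniformly in $f$. So every row has $\int W_x\to1$. By \eqref{eq:Thigh} and \eqref{eq:EL}, all values of $W$ are then large, and we call all rows high. In the rest of this subsection we assume that $\gamma=1$.

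\emph{Step 2: two classes of rows.} Let $f$ be a sequence of maximizers with $\|f\|/p\to\infty$. Let $s$ be the average of $f$ over $A$, and put
\[
\alpha:=a^{1/\Delta}s\le\|f\one_A\|,\qquad b:=\int_{A^c}f\le\|f\one_{A^c}\|.
\]
Let a component $F$ of $\sH-u$ have $v_F$ vertices, $e_F$ edges and $j_F$ neighbours of $u$. Then $j_F,e_F\ge1$ and $\Delta v_F=2e_F+j_F$. In the model $W_A^\cl$ each component is mapped entirely into $A$ or entirely into $A^c$. So in that model
\[
t_u(f)\le a^{v-2}\prod_F\big(\alpha^{j_F}+\omega^{e_F}b^{j_F}\big).
\]
By replacement, $\Psi(f)\ge0$ therefore implies
\begin{equation}\label{eq:Tcl}
L^{-1}\int h(f)\le\alpha^\Delta+\omega b^\Delta+O(\omega\alpha b\|f\|^{\Delta-2})+o(\|f\|^\Delta).
\end{equation}

The cross term is $o(\|f\|^\Delta)$. Indeed, otherwise $\omega\asymp1$ and $\alpha\asymp b\asymp\|f\|$ along a subsequence. The first relation gives $a\to0$, hence $\alpha\to0$. On the other hand $w:=\int f\asymp\|f\|$ satisfies $h(w)=O(Lw^\Delta)$, by Jensen's inequality and \eqref{eq:Tcl}. So $w\asymp1$ by Lemma \ref{lem:h}(c), a contradiction.

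By Lemma \ref{lem:h}(b), the left side of \eqref{eq:Tcl} is at least $(1-o(1))(\|f\one_A\|^\Delta+\|f\one_{A^c}\|^\Delta)$. Since $\lim\omega<1$, it follows that $\|f\one_{A^c}\|=o(\|f\|)$ and $\alpha\sim\|f\|$. In particular $s/p\to\infty$. By Jensen's inequality on $A$,
\[
a\,h(s)\le\int h(f)\le(1+o(1))Las^\Delta.
\]
So $s\to1$ by Lemma \ref{lem:h}(c), and $\|f-\one_A\|^\Delta=o(a)$.

Call $x$ \emph{high} if $\|W_x\|^\Delta>a/2$, and \emph{low} otherwise. Uniformly, high rows have $\|W_x-\one_A\|^\Delta=o(a)$ and low rows have $\|W_x\|=O(p)$. Comparing with the rows of $W_A^\cl$ shows that the high set differs from $A$ by a set of measure $o(a)$.

\emph{Step 3: the values.} We have $\lambda\asymp Lr^{\Delta-e}$, and high rows have norm $O(\sqrt r)$. So \eqref{eq:EL} and \eqref{eq:pair} give \eqref{eq:lowlow} again. They also give $h'(W(x,y))=O(L(p/\sqrt r)^{\Delta-1})=O(L\sqrt p)$ for $x$ low and $y$ high. All these values are small. If $x$ and $y$ are high, then $h'(W(x,y))\sim\Delta L$ by \eqref{eq:Thigh}, so $W(x,y)$ is large.

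\subsection{Rows of the same class coincide}

\begin{proof}[Proof of Proposition \ref{prop:two}]
In both cases almost every value $W(x,y)$ is small or large, and which one it is depends only on the classes of $x$ and $y$. For $x,x'$ in the same class, let
\[
f:=\Big(\frac{W_x^\Delta+W_{x'}^\Delta}2\Big)^{1/\Delta}.
\]
The function $(z_1\cdots z_k)^{1/\Delta}$ is concave on $\mathbb R_+^k$ for $k\le\Delta$. Hence $T(f)\ge\frac12(T(W_x)+T(W_{x'}))$. By Lemma \ref{lem:h}(d), $h(f)\le\frac12(h(W_x)+h(W_{x'}))$, with strict inequality wherever the two rows differ. Both rows maximize $\Psi$, so $W_x=W_{x'}$ almost everywhere, for almost all such pairs $x,x'$. By symmetry $W$ is a two-block graphon, and $c$ is the measure of the high set. The remaining assertions were proved above.
\end{proof}

\section{The block parameters are unique}\label{sec:unique}

We now regard $t$ and $I$ as functions of $(c,w_0,w_1,w_2)$:
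\[
t=\sum_{S\subset V(\sH)}c^{|S|}(1-c)^{v-|S|}\prod_{j=0}^2w_j^{e_j(S)},\qquad I=(1-c)^2h(w_0)+2c(1-c)h(w_1)+c^2h(w_2).
\]
Here $e_j(S)$ counts the edges with exactly $j$ ends in $S$. Let $T_j$ be the value of $T(W_x,W_y)$ when exactly $j$ of $x,y$ lie in the block of measure $c$. It is a polynomial in the parameters.

In an equilibrium with $0<c<1$ the two rows have equal worth, which says that $\partial_cI=2\lambda\,\partial_ct$. Together with \eqref{eq:EL}, this gives
\begin{equation}\label{eq:fixed}
h'(w_j)=G_j:=\frac{T_j\,\partial_cI}{2\,\partial_ct},\qquad j=0,1,2.
\end{equation}
Put $\hat c:=c+p^\Delta$. We measure distances in the coordinates $\xi:=\log\hat c$ and $y_j:=\log w_j$.

\begin{lem}\label{lem:box}
Let $z$ be the parameter vector of an equilibrium as in Proposition \ref{prop:two}, with $0<c<1$ and multiplier $\lambda$. Let $\mathcal B\ni z$ be a coordinate box of diameter $\rho=o(1)$.
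\begin{enumerate}
\item[(a)] On $\mathcal B$ we have $\partial_ct\sim P'(\theta)p^{e-\Delta}$ in case {\rm(H)}, and $\partial_ct\sim vc^{v-1}$ in case {\rm(K)}. In both cases $\partial_\xi t\asymp r^e$ and $0\le\partial_{y_j}t=O(r^e)$.
\item[(b)] At $z$ we have $0\le w_jh'(w_j)=O(\lambda r^e\hat c^{-j})$ for each $j$.
\item[(c)] If the bounds in {\rm(b)} hold throughout $\mathcal B$, then each $G_j$ varies on $\mathcal B$ by a factor $1+O(\rho)$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (H), note that $e_1(S)+e_2(S)\le\Delta|S|$, with equality exactly when $S\in\cS$. So $t/p^e$ is a polynomial in $c/p^\Delta$ whose coefficients converge to those of $P$. In case (K) we have $p^{\Delta/2}=O(c)$ and $e_0(S)+e_1(S)=\frac12(\Delta(v-|S|)+e_1(S))$. Since $\sH$ is connected, each $S\ne\emptyset,V(\sH)$ contributes $O(\sqrt p\,c^{v-1})$ to $\partial_ct$. The empty set contributes $O(p^e)=o(c^{v-1})$. This proves (a).

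Each $F\in\{t,T_0,T_1,T_2\}$ is a sum of expectations of monomials in the $w_j$, where the vertices of $\sH$ are placed in the block independently with probability $c$. On $\mathcal B$ we have $p=O(w_0)$, $w_0=O(w_1)$ and $w_1=O(w_2)$. So moving one vertex into the block multiplies a monomial by a factor between a positive constant and $O(p^{-\Delta})$. Hence conditioning a vertex to lie outside the block multiplies the expectation by $O(1)$, and conditioning it to lie inside multiplies the expectation by $O(1/\hat c)$. This can be iterated. It follows that the first and second derivatives of $F$ in $(\xi,y)$ are $O(F)$, and that $w_jT_j=O(t\hat c^{-j})$. The latter bound and \eqref{eq:EL} give (b). The former, together with (a), shows that $T_j$ and $\partial_ct$ vary by factors $1+O(\rho)$.

It remains to treat
\[
\partial_cI=2(1-c)(h(w_1)-h(w_0))+2c(h(w_2)-h(w_1)).
\]
At $z$ it equals $2\lambda\partial_ct\asymp\lambda r^e/\hat c$. We have $0\le h(w)\le wh'(w)$ for $w\ge p$. So under the hypothesis of (c), the gradient of $\partial_cI$ in $(\xi,y)$ is $O(\lambda r^e/\hat c)$ on $\mathcal B$. This proves (c).
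\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
If both graphons are constant, both equal $r$. So let the first have parameters $z=(c,w_0,w_1,w_2)$ with $0<c<1$, and denote the data of the second by primes. If the second is constant, we set those $w'_j$ that do not occur equal to $w_j$. By Proposition \ref{prop:two}, the box spanned by $z$ and $z'$ has diameter $\rho=o(1)$. Suppose that $\rho>0$. By Lemma \ref{lem:h}(d), on this box
\begin{equation}\label{eq:stiff}
0\le\frac{d\log w_j}{d\log h'(w_j)}=(1-w_j)h'(w_j)=o(1).
\end{equation}

\emph{Case $0<c'<1$.} Then $\lambda'\sim\lambda$, so the bounds of Lemma \ref{lem:box}(b) hold at both corners. They hold on the whole box because $wh'(w)$ increases for $w\ge p$. By \eqref{eq:fixed}, Lemma \ref{lem:box}(c) and \eqref{eq:stiff}, we get $y_j'-y_j=o(\rho)$ for all $j$. Since $t(z)=t(z')$, Lemma \ref{lem:box}(a) gives $\xi'-\xi=o(\rho)$. This is a contradiction.

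\emph{Case $c'=0$.} We are in case (H), and $\lambda'=O(\lambda)$, so Lemma \ref{lem:box}(c) applies as before. From $t(z)=t(z')$ we get $y_0'-y_0>0$ and $\rho=O(y_0'-y_0)$. In the constant graphon, the constant function $w_1$ has worth at most that of the actual rows. This says that $2\lambda'\partial_ct\le\partial_cI$ at $z'$. Hence
\[
h'(w_0')\le G_0(z')=(1+O(\rho))h'(w_0).
\]
By \eqref{eq:stiff}, $y_0'-y_0=o(\rho)$, a contradiction.

\emph{Case $c'=1$.} Now $t(z)=t(z')$ gives $y_2-y_2'>0$ and $\rho=O(y_2-y_2')$. In particular the bounds of Lemma \ref{lem:box}(b) hold on the box. Comparison with the constant function $w_1$ gives $2\lambda'\partial_ct\ge\partial_cI$ at $z'$. So $h'(w_2')\ge(1-O(\rho))h'(w_2)$, and \eqref{eq:stiff} gives $y_2-y_2'=o(\rho)$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:slope}]
Let $\zeta=p^{\Delta/2}$. By Proposition \ref{prop:two}, $c\asymp\zeta^2$ in case (H) and $c\asymp\zeta$ in case (K). In both cases Lemma \ref{lem:box}(a) and the identity $\partial_cI=2\lambda\partial_ct$ give
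\[
c\,\partial_ct\asymp p^e,\qquad c\,\partial_cI\asymp L\zeta^2.
\]
Keep $w_1$ and $w_2$ fixed, vary $c$ by a factor $1+o(1)$, and move $w_0$ so that the edge density stays constant. Along this path $dw_0/d\log c=O(cw_1+c^2)=O(p\zeta)$. Since initially $h'(w_0)=O(Lp^{\Delta-1})$, we have $h'(w_0)=O(L\zeta)$ and $h(w_0)=O(pL^2\zeta^2)$ throughout.

It follows that $\partial_cI$ changes by $o(L\zeta)$, which is a factor $1+o(1)$. The same is true of $\partial_ct$, by Lemma \ref{lem:box}(a). The motion of $w_0$ adds $O(\zeta p^e)$ to $dt/d\log c$ and $O(Lp\zeta^2)$ to $dI/d\log c$, and both are negligible. Thus $dt/d\log c\asymp p^e$ and $dI/dt=(2+o(1))\lambda$ along the path. We stop when $t=(r')^e$.
\end{proof}

\end{document}
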